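\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\dbb}[1]{[\![#1]\!]}
\newcommand{\K}{\mathrm{K}}
\newcommand{\QK}{\mathrm{QK}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\en}{\operatorname{end}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
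\newcommand{\sA}{\mathsf A}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Toda-type presentations for big quantum K theory]{Toda-Type Presentations for the Big Quantum K Theory of Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give generators and relations for the big equivariant quantum K ring of every flag variety $G/P$. The relations are Toda Hamiltonians, written in oscillator coordinates and transported along a Hamiltonian flow. The function generating the flow plays the role of the bulk parameter. The presentation is the limit $q=1$ of a presentation of the big quantum difference module, and it needs neither completion nor localization in the Novikov variables. For $\Fl(r_1,\dots,r_k;n)$ the relations are the coefficients of a single product of $2\times2$ matrices. At bulk parameter zero they reduce to the determinantal presentation of the small ring due to Amini, Huq-Kuruvilla, Mihalcea, Orr and Xu. As an application, we exhibit a family of bulk parameters along which the non-equivariant quantum K ring of $G/P$ is generically semisimple.
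\end{abstract}

\keywords{Big quantum K theory; flag varieties; Toda lattice; difference modules}
\subjclass[2020]{14M15, 14N35, 37K10}
\maketitle

\section{Introduction}

Let $G$ be a simply connected simple complex group, and let $T\subset B\subset P$ be a maximal torus, a Borel subgroup and a parabolic subgroup. Let $I$ index the simple roots of $G$, and let $I_P\subset I$ index those of the Levi factor of $P$. The flag variety $X=G/P$ has Novikov variables $Q=(Q_i)_{i\notin I_P}$. Its genus zero K-theoretic Gromov--Witten invariants define a family of products $\star_t$, depending on a formal bulk parameter $t\in\K_T(X)$ \cite{Giv00,Lee}. The resulting algebra
\[
\QK_T^{\rm big}(X)=\bigl(\K_T(X)_\Q\dbb{Q,t},\star_t\bigr)
\]
is the \emph{big} equivariant quantum K ring. It involves invariants with any number of marked points. Its fiber at $t=0$ is the \emph{small} ring, which involves at most three. The small product is polynomial in $Q$ \cite{ACT,KatoLoop}, so it defines a ring $\QK_T^{\rm poly}(X)=\K_T(X)[Q]$.

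For $X=\Fl(r_1,\dots,r_k;n)$, Amini, Huq-Kuruvilla, Mihalcea, Orr and Xu \cite[Theorem~1.1]{AHMOX} presented the small ring over $\K_T(\pt)\dbb Q$ by the coefficients of a tridiagonal determinant, whose entries have poles at $Q_i=1$. Their theorem extends the Toda presentation for complete flags \cite{GL,ACT17,MNS}, and is closely related to the Whitney presentation \cite{GMSXZZ,HK}. For $G/B$ in other types there are the type $C$ presentation of Kouno and Naito \cite{KN}, the minuscule relations of Brahma, Huang, Ikeda, Kouno and Yamaguchi \cite{BHIKY}, and the recent preprint \cite{qToda}, which obtains defining relations from $q$-difference Toda Hamiltonians. All these presentations concern the small ring. For the big theory there are reconstruction theorems of Iritani, Milanov and Tonita \cite{IMT} and of Givental \cite{Giv16}, for targets whose K ring is generated by line bundles.

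We extend the Toda presentation to the big ring, for all $G$ and $P$. Consider the Poisson algebra
\[
R=\K_T(\pt)[a_i,b_i:i\in I],\qquad \{a_i,b_j\}=\delta_{ij}(1-a_ib_i),\qquad \{a_i,a_j\}=\{b_i,b_j\}=0,
\]
and put $Q_i=1-a_ib_i$. Let $\chi_i\in\K_T(\pt)$ be the character of the $i$-th fundamental representation. Formula \eqref{eq:H} below defines \emph{Toda polynomials} $h_i\in\Z[a,b]$, $i\in I$, which do not depend on $P$. Given $f_1,\dots,f_N\in R$ and variables $z=(z_1,\dots,z_N)$, put $f=\sum z_kf_k$. Let $J_f\subset R_\Q\dbb z$ be the ideal generated by
\begin{equation}\label{eq:Jf}
a_j\quad(j\in I_P),\qquad\quad h_i+\{f,h_i\}+\tfrac1{2!}\{f,\{f,h_i\}\}+\cdots-\chi_i\quad(i\in I).
\end{equation}
Let $J_0\subset R$ be generated by the $a_j$, $j\in I_P$, and the $h_i-\chi_i$, $i\in I$.

\begin{Theorem}\label{thm:main}
Let $X=G/P$ be any flag variety.
\begin{enumerate}
\item[(a)] There is an isomorphism of $\K_T(\pt)[Q]$-algebras $\Psi_0\colon R/J_0\to\QK_T^{\rm poly}(X)$.
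\item[(b)] For every $f$ as above there is an element
\[
\tau=\sum_k z_k\Psi_0(f_k)+O(z^2)\in\K_T(X)_\Q[Q]\dbb z
\]
such that $\K_T(X)_\Q[Q]\dbb z$ is closed under $\star_\tau$, and there is an isomorphism of algebras over $\K_T(\pt)_\Q[Q]\dbb z$
\[
\Psi\colon\ R_\Q\dbb z/J_f\longrightarrow\bigl(\K_T(X)_\Q[Q]\dbb z,\star_\tau\bigr).
\]
It reduces to $\Psi_0$ at $z=0$, and $\Psi(f)=\sum_kz_k\,\partial\tau/\partial z_k$.
\item[(c)] If the $\Psi_0(f_k)$ reduce modulo $Q$ to a basis of $\K_T(X)$, then $t=\tau(z)$ is an invertible change of coordinates over $\K_T(\pt)_\Q\dbb Q$, and the $Q$-adic completion of $R_\Q\dbb z/J_f$ is isomorphic to $\QK_T^{\rm big}(X)$.
\end{enumerate}
\end{Theorem}

The series $\tau$ and the map $\Psi$ are computed from the quantized Toda Hamiltonians by the recursion \eqref{eq:rec}. We do not have a closed formula for them. The relations, on the other hand, can be written in closed form, since in part (c) one may choose $f$ to depend on the $b_i$ only. In type $A$ this gives the following statement, in which $T_1,\dots,T_n$ are the characters of $T$ on $\C^n$.

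\begin{Theorem}[see Section~\ref{sec:A}]\label{thm:A}
Let $X=\Fl(r_1,\dots,r_k;n)$. Choose $f_1,\dots,f_N\in\K_T(\pt)[b_1,\dots,b_{n-1}]$ representing a basis of $\K_T(X)$, and set
\[
\tilde a_i=\frac{1-Q_i\exp(b_i\,\partial f/\partial b_i)}{b_i},\qquad\text{where $Q_i=1$ for $i\notin\{r_1,\dots,r_k\}$}.
\]
Then $\QK_T^{\rm big}(X)$ is isomorphic to the quotient of $\K_T(\pt)_\Q[b_1,\dots,b_{n-1},b_{r_1}^{-1},\dots,b_{r_k}^{-1}]\dbb{Q,z}$ by the coefficients of $y$ in
\[
\prod_{\ell=1}^n(1+yT_\ell)-
\begin{pmatrix}1&y\end{pmatrix}
\begin{pmatrix}1&yb_1\\ \tilde a_1&y\end{pmatrix}\cdots
\begin{pmatrix}1&yb_{n-1}\\ \tilde a_{n-1}&y\end{pmatrix}
\begin{pmatrix}1\\1\end{pmatrix}.
\]
\end{Theorem}

At $z=0$ the matrix product becomes the determinant of \cite{AHMOX}. Proposition~\ref{prop:det} recovers the main theorem of that paper, over $\Z$ and with the same geometric generators.

We prove Theorem~\ref{thm:main} by first quantizing it. The algebra $R$ is the classical limit of a $q$-oscillator algebra $\cD$. In Section~\ref{sec:small} we show that the $G$-equivariant small difference module of $G/B$ is free of rank one over $\cD$. Passing to $G/P$ amounts to dividing by the right ideal generated by the $a_j$, $j\in I_P$. In Section~\ref{sec:big} we conjugate the Hamiltonians by ${\rm e}^{F/(1-q)}$, where $F$ quantizes $f$, while keeping this right ideal fixed. A uniqueness argument identifies the result with the big difference module (Theorem~\ref{thm:module}). The oscillators $b_j$ with $j\in I_P$ do not act on the difference module of $X$, but they may occur in $F$. They supply the bulk directions that line bundles on $X$ miss. As a result, no equivariant parameter has to be inverted in the statements, and the presentation specializes to the non-equivariant ring. We use this in Section~\ref{sec:ss} to prove generic semisimplicity along a family with $|I_P|$ parameters.

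\subsection{A logical roadmap}
Besides the foundations of quantum K theory, the proof of Theorem~\ref{thm:main} uses two external results. One is the Chevalley formula of Lenart, Naito and Sagaki \cite{LNS}, transferred to quantum K theory by Kato \cite{KatoLoop}. The other is Kato's pushforward \cite{KatoP}, which is also the main tool of \cite{AHMOX}. They are stated as Theorems~\ref{thm:chev} and~\ref{thm:kato}. No earlier presentation is assumed. Section~\ref{sec:ss} uses, in addition, the K-theoretic Peterson isomorphism.

Several ideas come from earlier work. The link between relativistic Toda systems and the Ablowitz--Ladik and $q$-boson variables is known in integrable systems \cite{KMZ,DP}. The $G$-equivariant difference module of $G/B$ and its shift operators were studied by Kato \cite{KatoD}. Flows of the form ${\rm e}^{F/(1-q)}$ were used for reconstruction by Givental \cite{Giv16}. Lemma~\ref{lem:unique} is a version of the Lax equation argument of \cite{IMT}. We apply it after localizing the equivariant parameters, as is done for quantum cohomology in \cite{HLYZZ}.

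\section{Preliminaries}

\subsection{Equivariant K theory of flag varieties}\label{sec:K}
Let $W\supset W_P$ be the Weyl groups of $G$ and $P$, and let $\pi\colon G/B\to X$ be the projection. The structure sheaves $\cO^w$ of the varieties $\overline{B^-wP/P}$, $w\in W/W_P$, form a basis of $\K_T(X)$ over $\K_T(\pt)$. We have $\pi_*\cO^w=\cO^{wW_P}$ for $w\in W$. Since $G$ is simply connected,
\begin{equation}\label{eq:basechange}
\K_G(\pt)=\Z[\chi_i:i\in I],\qquad \K_T(X)=\K_T(\pt)\otimes_{\K_G(\pt)}\K_G(X);
\end{equation}
see \cite[Section~6.1]{CG}.

For a weight $\lambda=\sum\lambda_i\varpi_i$, put $\cO(\lambda)=G\times_B\C_{-\lambda}$ and
\[
\|\lambda\|=\sum_{\alpha>0}|\langle\lambda,\alpha^\vee\rangle| .
\]
This is a $W$-invariant norm taking integer values on weights. Call $\lambda$ \emph{$P$-dominant} if $\lambda_j\ge0$ for all $j\in I_P$. By the Borel--Weil theorem, the classes $\pi_*\cO(\lambda)$ with $\lambda$ $P$-dominant form a $\Z$-basis of $\K_G(X)$. For arbitrary $\mu$, Demazure's formula shows that the weights of the fiber of $\pi_*\cO(\mu)$ lie in the convex hull of $-W_P\mu$. Therefore
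\begin{equation}\label{eq:BWB}
\pi_*\cO(\mu)\in\operatorname{span}_\Z\bigl\{\pi_*\cO(\lambda):\lambda\text{ is $P$-dominant},\ \|\lambda\|\le\|\mu\|\bigr\}.
\end{equation}
For $i\notin I_P$, let $L_i$ be the line bundle on $X$ with $\pi^*L_i=\cO(-\varpi_i)$.

We write $\Gamma=\K_T(\pt)_\Q$, and $\F$ for its fraction field. The ideal generated by $z_1,\dots,z_N$ is denoted by $\fm$.

\begin{Lemma}\label{lem:cyclic}
Let $M_i$, $i\notin I_P$, be endomorphisms of the $\Gamma\dbb{Q,z}$-module $\K_T(X)_\Q\dbb{Q,z}$ that reduce modulo $(Q,z)$ to multiplication by $L_i$. An endomorphism that commutes with all $M_i$ and kills $1$ is zero.
\end{Lemma}

\begin{proof}
The weights $w\varpi_i$, $i\notin I_P$, determine the coset $wW_P$, so the $L_i$ separate the fixed points of $X$. By the localization theorem they generate $\K_T(X)\otimes\F$ as an $\F$-algebra. By Nakayama's lemma, monomials in the $M_i$ applied to $1$ span the module after extending scalars to $\F\dbb{Q,z}$. The endomorphism kills all these vectors.
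\end{proof}

\subsection{Big quantum K theory and shift operators}
Let $\langle u_1,\dots,u_n\rangle_d$ be the equivariant Euler characteristic of $\prod\ev_k^*u_k$ on $\overline{\mathcal M}_{0,n}(X,d)$. The product $\star_t$ is defined by
\[
(\!(u\star_tv,w)\!)=\sum_{n,d}\frac{Q^d}{n!}\langle u,v,w,t^{\otimes n}\rangle_d,\qquad
(\!(u,v)\!)=\chi(X,uv)+\sum_{(n,d)\ne(0,0)}\frac{Q^d}{n!}\langle u,v,t^{\otimes n}\rangle_d .
\]
Put $\hbar=1-q$. Let $\mathbb L$ be the cotangent line at the first marked point of $\overline{\mathcal M}_{0,n+2}(X,d)$, and set
\[
\sT_t(u)=u+\sum_{(n,d)\ne(0,0)}\frac{Q^d}{n!}\,(\ev_1)_*\left(\frac{\ev_2^*u\cdot\ev_3^*t\cdots\ev_{n+2}^*t}{1-q\mathbb L}\right).
\]
In the Schubert basis, $\sT_t$ is an invertible matrix over $\F(q)\dbb{Q,t}$. The WDVV and string equations give the quantum differential equation (\cite{Giv00,Lee}, \cite[Section~2]{IMT})
\begin{equation}\label{eq:qde}
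\hbar\,\partial_u\sT_t=\sT_t\circ(u\,\star_t),\qquad u\in\K_T(X).
\end{equation}

For $\tau\in\fm\K_T(X)_\Q\dbb{Q,z}$ and $i\notin I_P$, define the \emph{shift operator}
\[
\sA_i^\tau=\sT_\tau^{-1}\circ L_i\,q^{Q_i\partial_{Q_i}}\circ\sT_\tau .
\]
Here $q^{Q_i\partial_{Q_i}}$ replaces $Q_i$ by $qQ_i$ everywhere, including inside $\tau$. These operators commute with each other, and $\sA_i^\tau Q_j=q^{\delta_{ij}}Q_j\sA_i^\tau$. We write $\sA_i$ when $\tau=0$. Put
\[
\cK=\K_T(X)_\Q[q^{\pm1}]\dbb{Q,z}.
\]
The next lemma is essentially in \cite[Section~2]{IMT}. We give a proof because we need it equivariantly, and for $\tau$ depending on $Q$.

\begin{Lemma}\label{lem:shift}
The operator $\sA_i^\tau$ preserves $\cK$. Its reduction at $q=1$ commutes with $u\,\star_\tau$ for every $u$.
\end{Lemma}

\begin{proof}
First take the formal parameter $t$, which does not depend on $Q$. We use localization on the graph spaces $\overline{\mathcal M}_{0,n+2}(X\times\bP^1,(d,1))$, as in \cite{GL}. Let $\C^*$ act on $\bP^1$ with cotangent weight $q$ at $0$. Insert $u\boxtimes\cO_0$ and $v\boxtimes\cO_\infty$ at the first two marked points, and $t$ at the others. The morphism $X\to\bP(V_{\varpi_i})$ gives a map from the graph space to a projective space of quasimaps. Let $\mathcal L_i$ be the pullback of $\cO(-1)$. We linearize it so that it restricts to $q^{d_i'}L_i$ on a fixed component with degree $d'$ over $0$.

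For $\epsilon\in\{0,1\}$, twist by $\mathcal L_i^\epsilon$ and sum the Euler characteristics with weights $Q^d/n!$. A stable component over $0$ contributes the denominator $(1-q)(1-q\mathbb L)$, whose first factor cancels against $\cO_0$. The same holds over $\infty$ with $q^{-1}$ in place of $q$. The sum is therefore
\[
\chi\Bigl(X,\ \bigl(L_iq^{Q_i\partial_{Q_i}}\bigr)^\epsilon\sT_t(u)\cdot\overline{\sT}_t(v)\Bigr),
\]
where the bar replaces $q$ by $q^{-1}$. Graph spaces are proper, so this series lies in $\Gamma[q^{\pm1}]\dbb{Q,t}$. The pairing $\chi(X,uv)$ is unimodular. Writing $*$ for the adjoint, we see that $\overline{\sT}{}_t^*\sT_t$ and $\overline{\sT}{}_t^*L_i\,q^{Q_i\partial_{Q_i}}(\sT_t)$ are matrices over $\Gamma[q^{\pm1}]\dbb{Q,t}$. The first is the identity modulo $(Q,t)$. Hence
\[
L_i\,q^{Q_i\partial_{Q_i}}(\sT_t)=\sT_t\,M_i(t)
\]
for a matrix $M_i(t)$ over the same ring.

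Now write $q^{Q_i\partial_{Q_i}}\tau=\tau+\hbar\delta$ with $\delta\in\fm\cK$. Then
\[
\sA_i^\tau=\sT_\tau^{-1}\sT_{\tau+\hbar\delta}\,M_i(\tau+\hbar\delta)\circ q^{Q_i\partial_{Q_i}}.
\]
By Taylor's formula, $\sT_\tau^{-1}\sT_{\tau+\hbar\delta}=\sum_n\frac1{n!}\sT_t^{-1}(\hbar\partial_\delta)^n\sT_t|_{t=\tau}$. By \eqref{eq:qde}, this matrix preserves $\cK$. This proves the first assertion.

Apply it to $\tau+z_0u$, with an extra variable $z_0$. The operators $\hbar\partial_{z_0}$ and $L_iq^{Q_i\partial_{Q_i}}$ commute. So do their conjugates $\hbar\partial_{z_0}+u\,\star_{\tau+z_0u}$ and $\sA_i^{\tau+z_0u}$. Setting $q=1$ and then $z_0=0$ gives the second assertion.
\end{proof}

\subsection{The Chevalley formula and Kato's pushforward}
We recall the quantum alcove model from \cite[Section~3.2]{LNS}. For $v\in W$ and a root $\beta>0$, the quantum Bruhat graph has an edge $v\to vs_\beta$ if $\ell(vs_\beta)-\ell(v)$ equals $1$ or $1-2\langle\rho,\beta^\vee\rangle$. Edges of the second kind are called \emph{quantum}.

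Let $C_\circ$ be the fundamental alcove for the hyperplanes $\langle\mu,\alpha^\vee\rangle\in\Z$. Given a weight $\lambda$, choose a shortest path of adjacent alcoves $C_\circ=C_0,C_1,\dots,C_m=C_\circ-\lambda$. Its length is $m=\|\lambda\|$. Write the $k$-th wall as $\langle\mu,\beta_k^\vee\rangle=-l_k$, where $-\beta_k$ points from $C_{k-1}$ to $C_k$. Let $\hat r_k$ be the affine reflection in this wall, and put $\tilde l_k=\langle\lambda,\beta_k^\vee\rangle-l_k$.

A set $A=\{k_1<\dots<k_p\}\subset\{1,\dots,m\}$ is \emph{$w$-admissible} if
\[
w\to ws_{\beta_{k_1}}\to\dots\to ws_{\beta_{k_1}}\cdots s_{\beta_{k_p}}=:\en(A)
\]
is a path in the quantum Bruhat graph. Let $A^-\subset A$ index its quantum edges, and put
\[
\wt(A)=-w\hat r_{k_1}\cdots\hat r_{k_p}(-\lambda),\qquad
c(A)=\prod_{k\in A}\operatorname{sgn}(\beta_k)\prod_{k\in A^-}q^{-\operatorname{sgn}(\beta_k)\tilde l_k}\,Q^{|\beta_k|^\vee},
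\]
where $Q^{\alpha_i^\vee}=Q_i$.

\begin{Theorem}[Kato; Lenart--Naito--Sagaki]\label{thm:chev}
On $G/B$, for every weight $\lambda$, every shortest alcove path as above, and every $w\in W$,
\begin{equation}\label{eq:chev}
\prod_{i\in I}\prod_{1\le k\le\lambda_i}(1-q^{-k}Q_i)\cdot\Bigl(\prod_{i\in I}\sA_i^{-\lambda_i}\Bigr)\cO^w=\sum_{A\ w\text{\rm-admissible}}c(A)\,{\rm e}^{-\wt(A)}\,\cO^{\en(A)} .
\end{equation}
\end{Theorem}

This is the Chevalley formula for an arbitrary weight on the semi-infinite flag manifold \cite[Theorem~33]{LNS}, read through Kato's isomorphism (\cite{KatoLoop}, \cite[Section~2]{KatoP}). That isomorphism matches Schubert classes and turns shift operators into twists by line bundles. In our conventions it inverts the characters of $T$. The formula in \cite{LNS} also contains, for each $i$, a sum over partitions $\kappa$ with at most $\max(\lambda_i,0)$ parts, weighted by $q^{-|\kappa|}Q_i^{\kappa_1}$. This sum equals $\prod_{1\le k\le\lambda_i}(1-q^{-k}Q_i)^{-1}$, and we have moved it to the left side.

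The second result is the noncommutative variant of \cite[Theorem~A]{KatoP}, proved in Section~2 of that paper.

\begin{Theorem}[Kato]\label{thm:kato}
Define the $\K_T(\pt)[q^{\pm1}]$-linear map
\[
\Phi\colon\K_T(G/B)[q^{\pm1}][Q_i:i\in I]\to\K_T(X)[q^{\pm1}][Q]
\]
by applying $\pi_*$ and setting $Q_j=1$ for $j\in I_P$. Then $\Phi\circ\sA_i=\sA_i\circ\Phi$ for all $i\notin I_P$.
\end{Theorem}

\section{A Toda-type presentation for the small difference module}\label{sec:small}

Let $\cD$ be the $\Z[q^{\pm1}]$-algebra generated by $a_i,b_i$, $i\in I$, subject to
\[
a_ib_i-q\,b_ia_i=1-q
\]
and to the condition that generators with different indices commute. With $Q_i=1-a_ib_i$ we have
\[
b_ia_i=1-q^{-1}Q_i,\qquad a_iQ_i=qQ_ia_i,\qquad b_iQ_i=q^{-1}Q_ib_i .
\]
It follows that $\cD$ is spanned over $\Z[q^{\pm1}]$ by the elements $Q^dm_\lambda$, where $d\in\Z_{\ge0}^I$ and
\[
m_\lambda=\prod_{\lambda_i>0}b_i^{\lambda_i}\prod_{\lambda_i<0}a_i^{-\lambda_i}.
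\]

The assignment
\[
a_i\mapsto\sA_i,\qquad b_i\mapsto\sA_i^{-1}(1-Q_i)=(1-q^{-1}Q_i)\sA_i^{-1}
\]
respects the relations, and $Q_i\in\cD$ acts as the Novikov variable of the same name. The left side of \eqref{eq:chev} is exactly $m_\lambda\cdot\cO^w$. The right side is a finite sum. Thus $\cD$ acts on the polynomial module $\K_T(G/B)[q^{\pm1}][Q_i:i\in I]$.

For each $\lambda$ fix a shortest alcove path. Let $\mathcal C(\lambda)$ be the set of nonempty $e$-admissible sets $A$ with $\en(A)=e$, where $e\in W$ is the identity.

\begin{Lemma}\label{lem:tri}
The following hold.
\begin{enumerate}
\item[(a)] $m_\lambda\cdot1=\cO(\lambda)+\sum_{A\in\mathcal C(\lambda)}c(A)\,\cO(\wt A)$.
\item[(b)] $\|\wt A\|<\|\lambda\|$ for $A\in\mathcal C(\lambda)$. If $\lambda$ is zero or conjugate to a minuscule weight, then $\mathcal C(\lambda)$ is empty.
\item[(c)] $\Phi\circ a_j=0$ for $j\in I_P$.
\end{enumerate}
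\end{Lemma}

\begin{proof}
(a) The operators $\sT_0$ and $L_i$ are defined $G$-equivariantly, so they commute with the left action of $W$ on $\K_T(G/B)$. Hence both sides are $W$-invariant. By localization, an invariant class is determined by its restriction to the fixed point $eB$. There $\cO^w$ restricts to $\delta_{w,e}$, and $\cO(\mu)$ restricts to ${\rm e}^{-\mu}$. So the two restrictions agree, by \eqref{eq:chev} with $w=e$.

(b) Fold the alcove path at the positions in $A$. This gives a path with $\|\lambda\|-|A|$ wall crossings from $C_\circ$ to $\hat r_{k_1}\cdots\hat r_{k_p}(C_\circ-\lambda)$. Since $\en(A)=e$, the map $\hat r_{k_1}\cdots\hat r_{k_p}$ is a translation, and the last alcove is $C_\circ-\wt A$. Hence $\|\wt A\|\le\|\lambda\|-|A|$.

The weight $\wt A$ is congruent to $\lambda$ modulo the root lattice. If $\lambda$ is zero or conjugate to a minuscule weight, then $\lambda$ lies in the convex hull of $W\wt A$. This would give $\|\lambda\|\le\|\wt A\|$, a contradiction.

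(c) Take $\lambda=-\varpi_j$. The hyperplane $\langle\mu,\alpha_j^\vee\rangle=1$ is a wall of $C_\circ+\varpi_j$ that separates it from $C_\circ$. So we may choose a shortest path that crosses it last. Then $\beta_m=-\alpha_j$, $\tilde l_m=0$, and $\hat r_m$ fixes $-\lambda$. Since $v\to vs_{\alpha_j}$ is an edge for every $v$, the $w$-admissible sets come in pairs $A$, $A\sqcup\{m\}$. The two members of a pair have the same weight, and their ends lie in the same coset of $W_P$. Their coefficients $c$ differ by a factor $-1$ or $-Q_j$. Their terms in \eqref{eq:chev} therefore cancel under $\Phi$.
\end{proof}

Define $\psi(D)=\Phi(D\cdot1)$ for $D\in\cD$. By Theorem~\ref{thm:kato},
\begin{equation}\label{eq:psi}
\psi(a_iD)=\sA_i\psi(D),\qquad\psi(Q_iD)=Q_i\psi(D)\qquad(i\notin I_P).
\end{equation}

\begin{Proposition}\label{prop:free}
The map $\psi$ induces an isomorphism
\[
\cD\Big/\sum_{j\in I_P}a_j\cD\ \longrightarrow\ \K_G(X)[q^{\pm1}][Q].
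\]
Moreover, the elements $Q^dm_\lambda$ form a $\Z[q^{\pm1}]$-basis of $\cD$.
\end{Proposition}

\begin{proof}
The map is well defined by Lemma~\ref{lem:tri}(a),(c). In the quotient we have $Q_jD=D$ for $j\in I_P$, and $m_\lambda=0$ unless $\lambda$ is $P$-dominant. So the quotient is spanned over $\Z[q^{\pm1}][Q_i:i\notin I_P]$ by the $m_\lambda$ with $\lambda$ $P$-dominant. By Lemma~\ref{lem:tri}(a),(b) and \eqref{eq:BWB}, $\psi(m_\lambda)-\pi_*\cO(\lambda)$ is a combination of classes $\pi_*\cO(\mu)$ with $\mu$ $P$-dominant and $\|\mu\|<\|\lambda\|$. Thus $\psi$ sends a spanning family to a basis, and it is an isomorphism. The case $P=B$ gives the last assertion.
\end{proof}

In particular, $\cD$ has no $\hbar$-torsion. We have $\cD/\hbar\cD=\Z[a,b]$ and $[a_i,b_i]=q^{-1}\hbar Q_i$. So $\hbar^{-1}[\,\cdot\,,\cdot\,]$ reduces at $q=1$ to the Poisson bracket of the introduction.

Let $\nu$ be the endomorphism of $\cD$, linear for left multiplication by $q^{\pm1}$ and all $Q_i$, given by
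\[
\nu(m_\lambda)=\sum_{A\in\mathcal C(\lambda)}c(A)\,m_{\wt A}.
\]
It is locally nilpotent by Lemma~\ref{lem:tri}(b). We define the \emph{Toda Hamiltonians} and the \emph{Toda polynomials} by the finite sums
\begin{equation}\label{eq:H}
H_i=\sum_{\mu}\dim(V_{\varpi_i})_\mu\sum_{p\ge0}(-\nu)^p(m_{-\mu})\in\cD,\qquad h_i=H_i|_{q=1}.
\end{equation}
If $\varpi_i$ is minuscule, this is simply
\begin{equation}\label{eq:minuscule}
H_i=\sum_{\mu\in W\varpi_i}m_{-\mu}.
\end{equation}
By Lemma~\ref{lem:tri}(a), $(1+\nu)^{-1}(m_\lambda)$ sends $1$ to $\cO(\lambda)$. Hence
\[
H_i\cdot1=\sum_\mu\dim(V_{\varpi_i})_\mu\,\cO(-\mu)=\chi_i .
\]
Proposition~\ref{prop:free} for $P=B$ shows that this property characterizes $H_i$. It also shows that the $H_i$ commute, because their commutators kill $1$.

\begin{Theorem}\label{thm:small}
Put $\cD_T=\K_T(\pt)\otimes_\Z\cD$. The $\K_T(\pt)$-linear extension of $\psi$ induces an isomorphism
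\[
\cD_T\Big/\Bigl(\sum_{j\in I_P}a_j\cD_T+\sum_{i\in I}\cD_T(H_i-\chi_i)\Bigr)\ \longrightarrow\ \K_T(X)[q^{\pm1}][Q].
\]
\end{Theorem}

\begin{proof}
We have $\psi(DH_i)=\chi_i\psi(D)$. So the isomorphism of Proposition~\ref{prop:free} is $\K_G(\pt)$-linear, if $\chi_i$ acts on its source by right multiplication by $H_i$. Now extend scalars to $\K_T(\pt)$ and use \eqref{eq:basechange}.
\end{proof}

\begin{Example}
Let $G=\mathrm{Sp}_4$, with $\alpha_1$ short. By \eqref{eq:minuscule} and Lemma~\ref{lem:tri}(b),
\[
h_1=a_1+b_1a_2+a_1b_2+b_1,\qquad h_2=a_2+a_1^2b_2+b_1^2a_2+b_2+\gamma(Q_1,Q_2),
\]
where $\gamma$ is a polynomial with $\gamma(0,0)=1$. The equation $\{h_1,h_2\}=0$ forces $\gamma=1-2Q_1+Q_1Q_2$. For $I_P=\{2\}$ we set $a_2=0$, hence $Q_2=1$, and find
\[
a_1^4-h_1a_1^3+(h_2+1)a_1^2-h_1a_1+1=Q_1 .
\]
With $h_i=\chi_i$, this is the usual small quantum K relation of $X=\bP^3$.
\end{Example}

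\section{Toda-type presentations for big quantum K theory}\label{sec:big}

\subsection{The big difference module}
Put $\cD_\Gamma=\Gamma\otimes_\Z\cD$ and $S=\Gamma[q^{\pm1}][Q]\dbb z$, where $Q=(Q_i)_{i\notin I_P}$. Let $\sE=\sum z_k\partial_{z_k}$. For a series in $z$, a subscript $n$ denotes its homogeneous part of degree $n$.

Choose lifts $F_k\in\cD_T$ of the $f_k$, and put $F=\sum z_kF_k$. The operator $\hbar^{-1}\operatorname{ad}F$ preserves $\cD_\Gamma\dbb z$. Therefore
\[
H_i^F:={\rm e}^{F/\hbar}H_i\,{\rm e}^{-F/\hbar}\in\cD_\Gamma\dbb z,\qquad H_i^F|_{q=1}={\rm e}^{\{f,\cdot\}}h_i .
\]
Set
\[
\cJ_F=\sum_{j\in I_P}a_j\,\cD_\Gamma\dbb z+\sum_{i\in I}\cD_\Gamma\dbb z\,(H_i^F-\chi_i).
\]
This subspace is stable under left multiplication by $S$ and by the $a_i$ with $i\notin I_P$.

\begin{Theorem}\label{thm:module}
There exist $\tau\in\K_T(X)_\Q[Q]\dbb z$ with $\tau=\psi(F)|_{q=1}+O(z^2)$, and an $S$-linear isomorphism
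\[
\Theta\colon\ \cD_\Gamma\dbb z/\cJ_F\longrightarrow\K_T(X)\otimes_{\K_T(\pt)}S,
\]
such that
\begin{equation}\label{eq:mirror}
\sT_\tau\bigl(\Theta(D)\bigr)=\sT_0\bigl(\psi(D\,{\rm e}^{F/\hbar})\bigr)\qquad\text{for all }D\in\cD_\Gamma\dbb z .
\end{equation}
Consequently, for $i\notin I_P$,
\begin{equation}\label{eq:intertwine}
\Theta(a_iD)=\sA_i^\tau\,\Theta(D),\qquad \Theta(\hbar\sE D+DF)=\bigl(\hbar\sE+(\sE\tau)\star_\tau\bigr)\Theta(D).
\end{equation}
\end{Theorem}

The link with Gromov--Witten theory comes from a uniqueness statement. Let $Y$ be a matrix over $\F(q)\dbb{Q,z}$ with $Y\equiv1\bmod\fm$. We call $Y$ an \emph{unfolding} if
\begin{enumerate}
\item[(i)] $Y^{-1}\sA_iY$ preserves $\cK$ for every $i\notin I_P$, and
\item[(ii)] $\Omega^Y:=Y^{-1}\hbar\,\sE(Y)$ has entries in $\Gamma\dbb{Q,z}$, and so does not depend on $q$.
\end{enumerate}
By Lemma~\ref{lem:shift} and \eqref{eq:qde}, the matrix $Y=\sT_0^{-1}\sT_\tau$ is an unfolding for every $\tau\in\fm\K_T(X)_\Q\dbb{Q,z}$, with $\Omega^Y=(\sE\tau)\star_\tau$.

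\begin{Lemma}\label{lem:unique}
An unfolding $Y$ is determined by the vector $\Omega^Y(1)$.
\end{Lemma}

\begin{proof}
The operators $\hbar\sE$ and $\sA_i$ commute. Hence so do their conjugates $\hbar\sE+\Omega^Y$ and $Y^{-1}\sA_iY$, both of which preserve $\cK$. Let $M_i^Y$ be the reduction of $Y^{-1}\sA_iY$ at $q=1$. Then $[\Omega^Y,M_i^Y]=0$.

Let $Y'$ be another unfolding with $\Omega^{Y'}(1)=\Omega^Y(1)$. Suppose that $Y\equiv Y'\bmod\fm^n$ for some $n\ge1$. Then $M_i^Y\equiv M_i^{Y'}$ and $\Omega^Y\equiv\Omega^{Y'}$ modulo $\fm^n$. Also $\Omega^Y$ and $\Omega^{Y'}$ vanish modulo $\fm$. Subtracting the degree $n$ parts of the two commutation relations therefore gives
\[
\bigl[\Omega_n^Y-\Omega_n^{Y'},\ \sA_i|_{q=1}\bigr]=0\qquad(i\notin I_P).
\]
Since $\Omega^Y_n-\Omega_n^{Y'}$ kills $1$, it vanishes by Lemma~\ref{lem:cyclic}. The equation $\hbar\sE(Y)=Y\Omega^Y$ in degree $n$ now gives $n\hbar Y_n=n\hbar Y_n'$. The lemma follows by induction.
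\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:module}]
\emph{Step 1: the quotient is free.} Extend $\psi$ to $\cD_\Gamma[\hbar^{-1}]\dbb z$, and put $\psi^F(D)=\psi(D{\rm e}^{F/\hbar})$. This map is $S$-linear. It kills $\cJ_F$, because
\[
(H_i^F-\chi_i)\,{\rm e}^{F/\hbar}={\rm e}^{F/\hbar}(H_i-\chi_i).
\]
Choose $D_w\in\cD_T$, $w\in W/W_P$, with $\psi(D_w)=\cO^w$ and $D_e=1$. By Theorem~\ref{thm:small}, every element of $\cD_\Gamma$ has the form
\[
\sum_wc_wD_w+\sum_{j\in I_P}a_jD_j'+\sum_{i\in I}D_i''(H_i-\chi_i),\qquad c_w\in\Gamma[q^{\pm1}][Q].
\]
Replacing $H_i$ by $H_i^F$ changes this expression by an element of $\fm\cD_\Gamma\dbb z$. Iterating degree by degree, we see that the $D_w$ span $\cD_\Gamma\dbb z/\cJ_F$ over $S$.

Let $Z$ be the matrix with columns $\psi^F(D_w)$. It is the identity modulo $\fm$, so its columns are linearly independent. Hence the $D_w$ form a basis, and
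\[
Z^{-1}\psi^F\colon\ \cD_\Gamma\dbb z/\cJ_F\longrightarrow\K_T(X)\otimes S
\]
is an isomorphism. By \eqref{eq:psi} and the identity $\sE({\rm e}^{F/\hbar})=\hbar^{-1}F{\rm e}^{F/\hbar}$, we have
\begin{equation}\label{eq:stable}
\sA_i\psi^F(D)=\psi^F(a_iD),\qquad\hbar\sE\,\psi^F(D)=\psi^F(\hbar\sE D+DF).
\end{equation}
So $Z^{-1}\sA_iZ$ is a matrix over $S$ composed with $q^{Q_i\partial_{Q_i}}$, and $C:=Z^{-1}\hbar\sE(Z)$ is a matrix over $\fm S$. Explicitly, the $w$-th column of $C$ is the expansion of $D_wF$ in the basis $(D_v)$ modulo $\cJ_F$.

\emph{Step 2: removing $q$ from the connection.} We look for a matrix $U\equiv1\bmod\fm$ over $S$ and a matrix $\Omega$ over $\fm\Gamma[Q]\dbb z$ such that $CU+\hbar\sE(U)=U\Omega$. In degree $n\ge1$ this equation reads
\begin{equation}\label{eq:rec}
\Omega_n-n\hbar\,U_n=C_n+\sum_{0<k<n}\bigl(C_{n-k}U_k-U_k\Omega_{n-k}\bigr).
\end{equation}
Every Laurent polynomial in $q$ is uniquely the sum of a constant and a multiple of $\hbar$. So \eqref{eq:rec} has a unique solution, and $\Omega_n$ and $U_n$ are polynomial in $Q$. The matrix $Y=ZU$ is then an unfolding with $\Omega^Y=\Omega$.

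\emph{Step 3: identification.} Put
\[
\tau=\sum_{n\ge1}\tfrac1n\,\Omega_n(1),\qquad\Theta=Y^{-1}\psi^F .
\]
By Step 1, $\Theta$ is an isomorphism. We have $\tau_1=C_1(1)|_{q=1}=\psi(F)|_{q=1}$ and $\sE\tau=\Omega(1)$. Lemma~\ref{lem:unique} applies to the unfoldings $Y$ and $\sT_0^{-1}\sT_\tau$, and shows that they are equal. This is \eqref{eq:mirror}. Conjugating \eqref{eq:stable} by $Y$ gives \eqref{eq:intertwine}.
\end{proof}

\subsection{The big quantum K ring}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Psi_0$ be the reduction at $q=1$ of the isomorphism in Theorem~\ref{thm:small}. It is a $\K_T(\pt)[Q]$-linear bijection $R/J_0\to\K_T(X)[Q]$. Likewise, reducing $\Theta$ at $q=1$ gives a $\Gamma[Q]\dbb z$-linear bijection
\[
\theta\colon\ R_\Q\dbb z/J_f\longrightarrow\K_T(X)_\Q[Q]\dbb z,
\]
which equals $\Psi_0$ modulo $\fm$. For $g$ in the source, let $\hat g=\theta\circ g\circ\theta^{-1}$ be the transported multiplication operator. Define
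\[
\Psi(g)=\hat g(1)=\theta\bigl(g\cdot\theta^{-1}(1)\bigr).
\]
The element $\theta^{-1}(1)$ is congruent to $1$ modulo $\fm$, so it is a unit. Hence $\Psi$ is bijective and reduces to $\Psi_0$.

By \eqref{eq:intertwine}, $\hat a_i=\sA_i^\tau|_{q=1}$ for $i\notin I_P$. The operator $\hat g$ commutes with these operators because $R$ is commutative. The operator $\Psi(g)\star_\tau$ commutes with them by Lemma~\ref{lem:shift}. Both send $1$ to $\Psi(g)$. Lemma~\ref{lem:cyclic} therefore gives
\[
\hat g=\Psi(g)\star_\tau\qquad\text{on }\K_T(X)_\Q\dbb{Q,z}.
\]
Thus $\Psi(gg')=\hat g\bigl(\Psi(g')\bigr)=\Psi(g)\star_\tau\Psi(g')$. In particular, the image of $\Psi$ is closed under $\star_\tau$. The second identity in \eqref{eq:intertwine} gives $\hat f=(\sE\tau)\star_\tau$, so $\Psi(f)=\sE\tau$. This proves (b).

Setting $z=0$ shows that $\Psi_0$ is multiplicative after tensoring with $\Q$. Its target is torsion free, so (a) follows.

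Under the hypothesis of (c), the linear part of $\tau$ is invertible over $\Gamma\dbb Q$. So the substitution $t=\tau(z)$ is an isomorphism $\Gamma\dbb{Q,t}\to\Gamma\dbb{Q,z}$. Completing the isomorphism in (b) proves (c).
\end{proof}

For a suitable choice of $f$, the series in \eqref{eq:Jf} can be summed.

\begin{Corollary}\label{cor:closed}
There are $f_1,\dots,f_N\in\K_T(\pt)[b_i:i\in I]$ whose images under $\Psi_0$ reduce modulo $Q$ to a basis of $\K_T(X)$. For any such choice,
\[
\QK_T^{\rm big}(X)\cong\Gamma\bigl[b_j\ (j\in I_P),\ b_i^{\pm1}\ (i\notin I_P)\bigr]\dbb{Q,z}\Big/\bigl(h_i(\tilde a,b)-\chi_i:i\in I\bigr),
\]
where $\tilde a_i=\bigl(1-Q_i\exp(b_i\,\partial f/\partial b_i)\bigr)/b_i$, and $Q_j=1$ for $j\in I_P$.
\end{Corollary}

For $j\in I_P$ the numerator of $\tilde a_j$ is divisible by $b_j$, so $b_j$ need not be inverted.

\begin{proof}
By Theorem~\ref{thm:main}(a), $\K_T(X)$ is generated by the images of all $b_i$ and of the $a_i$ with $i\notin I_P$. For $i\notin I_P$ the image of $a_i$ is the inverse of the image of $b_i$. By the Cayley--Hamilton theorem, it is a polynomial in the image of $b_i$ over $\K_T(\pt)$. So the $f_k$ exist.

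We have $\{f,b_i\}=0$ and $\{f,Q_i\}=Q_i\,b_i\,\partial f/\partial b_i$. Thus the automorphism ${\rm e}^{\{f,\cdot\}}$ of $R_\Q\dbb z$ fixes $b_i$ and sends $Q_i$ to $Q_i\exp(b_i\,\partial f/\partial b_i)$. Since $a_ib_i=1-Q_i$, it sends $a_i$ to $\tilde a_i$, and hence $h_i$ to $h_i(\tilde a,b)$. The relation $a_j=0$ gives $Q_j=1$ for $j\in I_P$. In the $Q$-adic completion, $b_i$ is invertible for $i\notin I_P$, and $a_i=(1-Q_i)/b_i$ may be eliminated. Now apply Theorem~\ref{thm:main}(c).
\end{proof}

All these statements specialize to non-equivariant K theory, with $\chi_i$ replaced by $\dim V_{\varpi_i}$. We illustrate them by computing a six-point invariant.

\begin{Example}
Let $X=\bP^1$, without equivariance, and let $p$ be the class of a point. Here $h=a+b$ and $\Psi_0(1-a)=p$. Take $f=z(1-a)$. The flow fixes $a$ and sends $Q$ to $Q{\rm e}^{za}$. Multiplying the relation by $a$ gives
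\[
(1-a)^2=Q\,{\rm e}^{za},\qquad\text{with}\quad\Psi(1-a)=d\tau/dz .
\]
With $F=z(1-a)$, the vector $v=\psi({\rm e}^{F/\hbar})$ satisfies
\[
(\hbar\partial_z)^2v=Q{\rm e}^z\sum_{k\ge0}\frac{(-z)^k}{k!}(\hbar\partial_z)^kv .
\]
So in the basis $1$, $1-a$, the matrix $C$ is independent of $q$ modulo $z^4$, and its first column is $zp$. Then \eqref{eq:rec} gives $\tau=zp+O(z^5)$. Solving the relation yields
\[
p\star_{zp}p=Q{\rm e}^z\Bigl(1-zp+\tfrac12Qz^2+Qz^3\bigl(\tfrac12-\tfrac23p\bigr)\Bigr)+O(z^4).
\]
Pair this with $p$, use $\langle p^{\otimes n}\rangle_1=1$, and take the coefficient of $Q^2$. The result is
\[
\sum_n\langle p^{\otimes(n+3)}\rangle_2\,\frac{z^n}{n!}=1+z+\frac{z^2}{2}+\frac{z^3}{3}+O(z^4),
\]
so $\langle p^{\otimes6}\rangle_2=2$. This agrees with the geometry. Degree two maps sending six marked points to six given points form a surface birational to a $(\Z/2)^5$-cover of $\bP^2$ branched along six lines. This cover is a nodal K3 surface, with $\chi(\cO)=2$.
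\end{Example}

\section{Partial flag varieties of type A}\label{sec:A}

Let $G=\SL_n$ and $X=\Fl(r_1,\dots,r_k;n)$, with tautological bundles $0=\cS_0\subset\cS_1\subset\dots\subset\cS_{k+1}=\C^n$ of ranks $r_0=0,r_1,\dots,r_{k+1}=n$. The Novikov variables are $Q_{r_1},\dots,Q_{r_k}$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
All fundamental weights are minuscule. By \eqref{eq:minuscule}, $h_\ell$ is a sum of monomials indexed by the $\ell$-element subsets $K\subset\{1,\dots,n\}$. For $1\le i<n$, the monomial of $K$ has a factor $a_i$ if $i\in K$ and $i+1\notin K$, and a factor $b_i$ if $i\notin K$ and $i+1\in K$. Therefore, with $h_0=h_n=1$,
\begin{equation}\label{eq:transfer}
\sum_{\ell=0}^nh_\ell\,y^\ell=
\begin{pmatrix}1&y\end{pmatrix}
\begin{pmatrix}1&yb_1\\ a_1&y\end{pmatrix}\cdots
\begin{pmatrix}1&yb_{n-1}\\ a_{n-1}&y\end{pmatrix}
\begin{pmatrix}1\\1\end{pmatrix}.
\end{equation}
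The theorem now follows from Corollary~\ref{cor:closed}.
\end{proof}

We next compare the case $z=0$ with \cite{AHMOX}. Put $n_j=r_{j+1}-r_j$ and $Q_0=0$. For variables $e^{(j)}_\ell$, with $0\le j\le k$ and $1\le\ell\le n_j$, set
\[
B_j=y^{n_j}\frac{Q_{r_j}}{1-Q_{r_j}}\,e^{(j)}_{n_j},\qquad A_j=1+\sum_{\ell=1}^{n_j}y^\ell e^{(j)}_\ell+B_j .
\]
Let $\Delta(y)$ be the tridiagonal determinant with diagonal $A_0,\dots,A_k$, superdiagonal $B_1,\dots,B_k$, and all subdiagonal entries equal to $1$.

\begin{Proposition}\label{prop:det}
After inverting the elements $1-Q_{r_j}$, the ring $\QK_T^{\rm poly}(X)$ is generated by the classes $e^{(j)}_\ell=\wedge^\ell(\cS_{j+1}/\cS_j)$, and its ideal of relations is generated by the coefficients of $\prod_\ell(1+yT_\ell)-\Delta(y)$.
\end{Proposition}

The $Q$-adic completion of this statement is \cite[Theorem~1.1]{AHMOX}.

\begin{proof}
Let $R'$ be the localization of $R/(a_i:i\in I_P)$ at the elements $1-Q_{r_j}$. Put $a_n=b_0=1$, and substitute
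\[
e^{(j)}_\ell=a_{r_{j+1}}b_{r_{j+1}-\ell}.
\]
This identifies $R'$ with the algebra on the $e^{(j)}_\ell$ over $\K_T(\pt)[Q_{r_j},(1-Q_{r_j})^{-1}]_{j=1}^k$ with the single relation $\prod_je^{(j)}_{n_j}/(1-Q_{r_j})=1$. Indeed, the inverse map is given by
\[
a_{r_{j+1}}=\prod_{i\le j}\frac{e^{(i)}_{n_i}}{1-Q_{r_i}},\qquad b_{r_{j+1}-\ell}=\frac{e^{(j)}_\ell}{a_{r_{j+1}}}.
\]
The single relation is the coefficient of $y^n$ in $\prod_\ell(1+yT_\ell)-\Delta(y)$.

We claim that \eqref{eq:transfer} equals $\Delta(y)$ in $R'[y]$. Let $(U_i,V_i)$ be the product of the row vector and the first $i-1$ square matrices in \eqref{eq:transfer}, and put $U_{n+1}=U_n+V_n$ and $V_0=0$. Then
\[
U_{i+1}=U_i+a_iV_i\quad(1\le i\le n),\qquad V_{i+1}=y(b_iU_{i+1}+Q_iV_i)\quad(0\le i<n).
\]
Put $u_j=U_{r_j+1}$, so that $u_0=1$ and $u_{k+1}$ is \eqref{eq:transfer}. For $r_j<i<r_{j+1}$ we have $a_i=0$ and $Q_i=1$. Hence
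\[
V_{r_{j+1}}=u_j\sum_{\ell=1}^{n_j}y^\ell b_{r_{j+1}-\ell}+y^{n_j}Q_{r_j}V_{r_j},\qquad u_{j+1}-u_j=a_{r_{j+1}}V_{r_{j+1}}.
\]
For $j\ge1$ the second identity gives $(1-Q_{r_j})V_{r_j}=b_{r_j}(u_j-u_{j-1})$. Substituting, we obtain $u_{j+1}=A_ju_j-B_ju_{j-1}$. This is the recursion satisfied by the leading principal minors of the tridiagonal matrix, so $u_{k+1}=\Delta(y)$.

By Theorem~\ref{thm:main}(a), it remains to identify the generators. Let $\mathcal F_\bullet$ be the tautological flag on $G/B$. By Lemma~\ref{lem:tri}(a),(b), the element $a_{r_{j+1}}b_{r_{j+1}-\ell}$ sends $1$ to $\det(\mathcal F_{r_{j+1}}/\mathcal F_{r_{j+1}-\ell})$. By the Borel--Weil theorem, its pushforward to $X$ is $\wedge^\ell(\cS_{j+1}/\cS_j)$.
\end{proof}

\section{Generic semisimplicity}\label{sec:ss}

The small quantum cohomology of $G/P$ is often not semisimple. For big quantum cohomology, see Perrin and Smirnov \cite{PS} in the coadjoint case, and Li, Liu, Yu and Zhang \cite{LLYZ} in general. Our presentation gives a short proof of the K-theoretic statement, together with a specific family that suffices. As in \cite{PS}, we deduce semisimplicity from regularity. In this section we work non-equivariantly.

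\begin{Theorem}\label{thm:ss}
Let $f=\sum_{j\in I_P}z_jb_j$, and let $\tau$ be as in Theorem~\ref{thm:main}. The algebra $\mathcal B=(\K(X)_\Q[Q]\dbb z,\star_\tau)$ becomes semisimple over the fraction field of $\Q[Q]\dbb z$. In particular, the big quantum K ring of $G/P$ is generically semisimple.
\end{Theorem}

\begin{proof}
Let $\mathcal Z=\Q[a,b]/(h_i-\dim V_{\varpi_i}:i\in I)$. By Theorem~\ref{thm:main}(a), this is $\QK^{\rm poly}(G/B)_\Q$. By the K-theoretic Peterson isomorphism \cite[Corollary~C]{KatoLoop}, $\mathcal Z[Q_i^{-1}:i\in I]$ is a localization of the rational K-homology ring of the affine Grassmannian of $G$. The Chern character identifies the latter with the rational homology ring, which is a polynomial ring \cite{Bott}. So $\mathcal Z[Q_i^{-1}:i\in I]$ is regular.

Let $\phi={\rm e}^{-\{f,\cdot\}}$. It is the identity modulo $\fm$. Applying it to the presentation in Theorem~\ref{thm:main}(b), we obtain
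\[
\mathcal B\cong\mathcal Z\dbb z/(\phi(a_j):j\in I_P),\qquad\phi(a_j)\equiv a_j+Q_jz_j\bmod\fm^2 .
\]
Let $\mathfrak p$ be a prime of $\mathcal B$ lying over the prime $\fm$ of $\Q[Q]\dbb z$. It contains no $Q_i$ with $i\notin I_P$, and $Q_j\equiv1\bmod\mathfrak p$ for $j\in I_P$. Hence $\mathcal Z\dbb z$ is regular at $\mathfrak p$. Its cotangent space there is the direct sum of the cotangent space of $\mathcal Z$ and the span of the $z_j$. The element $\phi(a_j)$ projects to $z_j$ in the second summand. So the $\phi(a_j)$ are part of a regular system of parameters, and $\mathcal B_{\mathfrak p}$ is regular.

Since $\mathcal B$ is finite over $\Q[Q]\dbb z$, these primes give all the maximal ideals of the localization $\mathcal B_\fm$. Thus $\mathcal B_\fm$ is reduced, and so is the generic fiber of $\mathcal B$. A reduced finite-dimensional commutative algebra is semisimple. Finally, the discriminant of the trace form of $\star_t$ is nonzero at $t=\tau$, so it is a nonzero series in $Q$ and $t$.
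\end{proof}

\end{document}
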